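# Standard monomials and highest weight vectors for conjugacy classes of matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine an initial ideal of the closure of every conjugacy class of $n\times n$ matrices, in every characteristic. It is squarefree, and every nilpotent orbit closure degenerates to a reduced union of matrix Schubert varieties. We then give one determinantal formula for bases of highest weight vectors of all weights. It yields bases for $k[\mathfrak{gl}_n]$ over the invariants, bases for every conjugacy class closure, and explicit good filtrations. We also prove the Chou–Hanada conjecture on higher Specht bases of Garsia–Procesi modules, which is the corresponding problem for the Weyl group.

## 1. Introduction

Let $k$ be an algebraically closed field, $G=\mathrm{GL}_n$, and $U$ the upper unitriangular subgroup. The group $G$ acts on $A=k[\mathrm{Mat}_n]=k[x_{ij}]$ by $(gf)(X)=f(g^{-1}Xg)$. We have $A^G=k[\sigma_1,\dots,\sigma_n]$, where $\sigma_i(X)=\operatorname{tr}\wedge^iX$. Write $\mathcal O_\eta$ for the nilpotent class of Jordan type $\eta$, and $I_\eta$ for the ideal of its closure.

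### Previous results

In characteristic zero, Kostant [Ko] proved that the module $A^U_\chi$ of highest weight vectors of weight $\chi$ is free over $A^G$. The degrees of a basis are given by the Lascoux–Schützenberger charge, and there is a similar rule for nilpotent orbit closures [Sh]. Closures of conjugacy classes are normal [KP, Do], and their coordinate rings have good filtrations [Do].

Much less is known about the vectors themselves. Tange [T1] gave bases of $A^U_\chi$ and $k[\overline{\mathcal O}_\eta]^U_\chi$ when $\chi_2\le0$ or $\chi_{n-1}\ge0$. For general $\chi$, the bases announced by Donin turned out to be only spanning sets [T2]. Dent and Tange [DT] constructed spanning sets in arbitrary characteristic.

Generators of $I_\eta$ in characteristic zero are due to Weyman [W]; see [Hu] for minimal ones. Bases without closed formulas come from canonical bases (see [Ba] for functions on the group) and from Littelmann's theory for affine Schubert varieties. The latter are hard to compute, which motivated the program of [KLMW] to find an explicit standard monomial theory.

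To my knowledge, Theorems A–D below are new.

### Standard monomials

For $M\in\mathbb N^{n\times n}$ put $x^M=\prod x_{ij}^{M_{ij}}$ and $\omega(M)=\sum jM_{ij}$. Order monomials first by degree, then by preferring *smaller* $\omega$, and then lexicographically with
$$x_{n1}>\dots>x_{11}>x_{n2}>\dots>x_{12}>\dots>x_{1n}.$$
The leading monomial of any minor is its antidiagonal term. Write $\operatorname{in}I$ for the initial ideal. For homogeneous $f$, let $\operatorname{in}_\omega f$ be the sum of its terms of least $\omega$.

An *antidiagonal* is a sequence of cells whose column indices strictly increase and whose row indices strictly decrease. For $0\le i,j\le n$, let $a_M(i,j)$ be the greatest length of an antidiagonal in the support of $M$ inside the upper left $i\times j$ corner. For a function $a$ on $\{0,\dots,n\}^2$ and $h\ge1$, set
$$\rho_h(a)=\max_{\substack{0\le j_q\le n\\ j_0=j_h=n}}\Big(\sum_{q=1}^{h}a(j_{q-1},j_q)-\sum_{q=1}^{h-1}j_q\Big).\tag{1}$$
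Call $M$ **$\eta$-standard** if
$$\rho_h(a_M)\le\sum_b\max(\eta_b-h,0)\qquad\text{for all }h\ge1.\tag{2}$$
This condition depends only on the support of $M$. Recall that $X\in\overline{\mathcal O}_\eta$ exactly when the numbers $\operatorname{rk}X^h$ satisfy the same bounds.

A *partial permutation* is a $0,1$-matrix $v$ with at most one $1$ in each row and column. Its matrix Schubert variety is $X_v=\overline{B_-vB}$, where $B_-$ and $B$ are the lower and upper triangular groups.

**Theorem A.**

1. Let $C$ be a conjugacy class whose invariant factors have degrees $\eta_1\ge\eta_2\ge\cdots$. Then $\operatorname{in}I(\overline C)$ is spanned by the $x^M$ with $M$ not $\eta$-standard. In particular, it is squarefree, and the $\eta$-standard monomials form a basis of $k[\overline C]$.
2. We have $\operatorname{in}_\omega I_\eta=\bigcap_v I(X_v)$, where $v$ runs over the partial permutations in $\mathcal O_\eta$ with $\dim X_v=\dim\mathcal O_\eta$.

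For example, the variety of square-zero $4\times4$ matrices, of degree $28$, degenerates to six matrix Schubert varieties, of degrees $1,1,6,6,7,7$.

### Highest weight vectors

Let $\kappa_j$ be the $j$-th column sum of $M$. The monomial $x^M$ has weight $\chi=\chi(M)$, where $\chi_i=\kappa_i-\sum_jM_{ij}$. Write $M_{>i,j}=\sum_{a>i}M_{aj}$, and similarly for other partial sums. Call $M$ **dominant** if
$$M_{>i,j}\ge M_{\ge i,j+1}\qquad(1\le i\le n,\ 1\le j<n),\tag{D1}$$
$$\chi_i+M_{i,>j}\ge\chi_{i+1}+M_{i+1,\ge j}\qquad(1\le i<n,\ 1\le j\le n).\tag{D2}$$
Then $\kappa$ and $\chi$ are weakly decreasing.

For dominant $M$, take indeterminates $z_{cd}$ and form the matrix
$$\mathcal D=\big(z_{cd}\,x_{ij}+\delta_{cd}\delta_{ij}\big).$$
Its rows are indexed by $(i,c)$ with $1\le i\le n$ and $\chi_n<c\le\kappa_1$. Its columns are indexed by $(j,d)$ with $1\le j\le n$ and $1\le d\le\kappa_1$. Put
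$$z^{[M]}=\prod_{i,j}\prod_{t=1}^{M_{ij}}z_{\,\chi_i+M_{i,>j}+t,\;M_{>i,j}+t}.$$
Since $\sum\chi_i=0$, the rows with $c>\chi_i$ form a square matrix. Define
$$f_M=\text{the coefficient of }z^{[M]}\text{ in the minor of }\mathcal D\text{ on the rows with }c>\chi_i.$$
This polynomial has integer coefficients and does not depend on $k$.

**Theorem B.** For dominant $M$, the polynomial $f_M$ is a homogeneous highest weight vector of weight $\chi(M)$, with leading term $\pm x^M$. Moreover:

1. The $f_M$ form a $k$-basis of $A^U$.
2. Put $\theta_i=\prod_{a+b=i+1}x_{ab}$. The $f_M$ such that $\chi(M)=\chi$ and none of $\theta_1,\dots,\theta_n$ divides $x^M$ form a basis of $A^U_\chi$ over $A^G$.
3. For $C$ and $\eta$ as in Theorem A, the $f_M$ with $M$ dominant and $\eta$-standard restrict to a basis of $k[\overline C]^U$.

Thus the leading exponents of $A^U$ are the lattice points of the cone of nonnegative matrices satisfying (D1) and (D2). The $f_M$ indexed by the Hilbert basis of this cone therefore generate $A^U$, and every $k[\overline C]^U$, in all characteristics.

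For example, take $n=3$ and $x^M=x_{31}^2x_{12}$. Then $\chi=(1,1,-2)$, $z^{[M]}=z_{-1,1}z_{0,2}z_{2,1}$, and
$$f_M=\pm\big(x_{31}(X^2)_{32}-x_{32}(X^2)_{31}\big).$$

More generally, let $\tau$ be a semistandard tableau with entries at most $n$ on the Young diagram $\{(i,c):\chi_n<c\le\chi_i\}$. Delete from $\mathcal D$ the rows $(i,c)$ such that $i$ occurs in column $c$ of $\tau$. Let $f_{M,\tau}$ be the coefficient of $z^{[M]}$ in the determinant that remains. Write $\nabla(\chi)$ for the induced module of highest weight $\chi$.

**Theorem C.** The $f_{M,\tau}$ with $M$ dominant and $\eta$-standard form a basis of $k[\overline C]$. List these $M$ by increasing degree, and within each degree by lexicographically increasing weight. Then the $f_{M,\tau}$ belonging to any initial segment span a $G$-submodule, and the section at $M$ is $\nabla(\chi(M))$. The same holds for $A$, using all dominant $M$.

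### Diagonal matrices

Let $k=\mathbb C$. Restricting $I_{\mu'}$ to diagonal matrices gives an ideal $J_\mu\subset\mathbb C[y_1,\dots,y_n]$. The quotient $R_\mu$ is the Garsia–Procesi module, the cohomology of a Springer fibre [DP].

Let $S$ be a standard tableau, with cocharge labelling $\operatorname{cc}(S)$ and catabolizability type $\operatorname{ctype}(S)$; both are recalled in §6. For a bijective filling $T$ of the same shape, let $\mathsf a_T$ be its row symmetrizer and $\mathsf b_T$ its column antisymmetrizer. The *higher Specht polynomial* is
$$F_T^S=\mathsf b_T\mathsf a_T\prod_{\text{boxes }b}y_{T(b)}^{\operatorname{cc}(S)(b)}.$$

**Theorem D.** For every partition $\mu$ of $n$, the $F_T^S$ with $S,T$ standard of the same shape and $\operatorname{ctype}(S)\unrhd\mu$ form a basis of $R_\mu$.

This is the Chou–Hanada conjecture, as stated in [CGH]. It was known for $\mu=(1^n)$ [ATY], and for hooks and shapes with at most three rows [CGH]. Its proof is independent of Theorems A–C. It rests on the same principle, that standard monomials are compatible with Schensted insertion.

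### Sources of the methods

Theorem A(2) is an analogue, for the loop quiver, of the type A quiver degenerations of [KMS, KKR]. Our Frobenius splitting is modelled on that of Mehta and van der Kallen [MvdK], and its use on initial ideals follows Knutson [Kn]. The minors of $\mathcal D$ are quiver semi-invariants of Schofield's type. Extracting a coefficient with a prescribed Littlewood–Richardson leading term follows an idea of Howe, Tan and Willenbring [HTW]. Standard facts on insertion and crystals are taken from [BS].

## 2. Rank functions

For a partial permutation $w$, let $r_w(i,j)$ be the rank of its upper left $i\times j$ corner. Increasing either argument by one increases $r_w$ by $0$ or $1$.

The *row word* of $M$ is the concatenation, for $j=1,\dots,n$, of the words $1^{M_{1j}}\cdots n^{M_{nj}}$. Let $P_j$ be the Schensted insertion tableau of the first $j$ of these words. Antidiagonals correspond to strictly decreasing subsequences, and deleting the letters greater than $i$ commutes with insertion. So Schensted's theorem gives
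$$a_M(i,j)=\#\{\text{entries}\le i\text{ in the first column of }P_j\}.\tag{3}$$

**Lemma 1.** For every $M$ there is a partial permutation $w$ with $a_M=r_w$.

*Proof.* Row insertion never removes an element from the set of entries of the first column. From $P_{j-1}$ to $P_j$ this set gains at most one element, since $a_M(n,j)\le a_M(n,j-1)+1$. Put $w_{ij}=1$ if it gains $i$, and apply (3). ∎

For $1\le i<n$, call a rank function $a$ *reducible at $i$* if
$$a(i,j)=\max\big(a(i-1,j),\,a(i+1,j)-1\big)\quad\text{for all }j,\tag{4}$$
or if the transposed condition holds.

**Lemma 2.** Suppose two rank functions are reducible at $i$ and agree whenever neither argument is $i$. Then they have the same $\rho_h$ for all $h$.

*Proof.* It suffices to show that the maximum in (1) is attained with no $j_q$ equal to $i$. By symmetry assume (4). An index $j_q=i$ occurs only in the terms
$$a(j_{q-1},i)+a(i,j_{q+1})-i.$$
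If $a(i,j_{q+1})=a(i-1,j_{q+1})$, replace $j_q$ by $i-1$. Otherwise $a(i+1,j_{q+1})=a(i,j_{q+1})+1$, and we replace $j_q$ by $i+1$. Neither replacement decreases the sum. Repeat for each occurrence of $i$. ∎

The next proof combines cyclic shifts, in the sense of Geck and Pfeiffer, with the column removal of [KP].

**Proposition 3.** For every partial permutation $w$ there is a partial permutation $v$ with $r_v\ge r_w$ and $\operatorname{rk}v^h\le\rho_h(r_w)$ for all $h\ge1$.

*Proof.* We use induction on $n$, and then on the sum of the indices of the nonzero columns of $w$.

Let $s_i$ be the matrix of the transposition $(i,i+1)$. For a partial permutation $u$, the rank functions of $u$ and $s_iu$ agree outside row $i$. One of these two matrices, denoted $u^-$, satisfies (4). One, denoted $u^+$, satisfies
$$r_{u^+}(i,j)=\min\big(r_u(i-1,j)+1,\,r_u(i+1,j)\big)\quad\text{for all }j.$$
Indeed, $u^+$ has the leftmost $1$ of rows $i,i+1$ in row $i$, and $u^-$ has it in row $i+1$.

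*Case 1: for some $i$, column $i$ of $w$ is zero and column $i+1$ is not.* Put $u=ws_i$ and $w'=u^-$. Both $r_w$ and $r_{w'}$ are reducible at $i$, so Lemma 2 gives $\rho_h(r_{w'})=\rho_h(r_w)$.

By induction choose $v'$ for $w'$, and put $y=(v')^+$. Outside row $i$ we have $r_y=r_{v'}\ge r_{w'}=r_u$. The formula for $r_{(v')^+}$ then gives $r_y\ge r_u$ in row $i$ also.

Let $v$ be $y$ or $ys_i$. Outside column $i$ we have $r_v=r_y\ge r_u=r_w$. In column $i$,
$$r_v(b,i)\ge r_v(b,i-1)\ge r_w(b,i-1)=r_w(b,i).$$
One of the two choices of $v$ is conjugate to $v'$, and that choice works.

*Case 2: the nonzero columns of $w$ are $1,\dots,m$.* If $m=0$ or $m=n$, take $v=w$, and take all interior indices in (1) equal to $m$.

Otherwise let $w_1$ be the upper left $m\times m$ corner of $w$, and choose $v_1$ for $w_1$ by induction. The number of zero columns of $v_1$ is at most $m-\operatorname{rk}w_1\le n-m$. Extend $v_1$ to an $n\times n$ matrix $v$ by placing a $1$ in each of these columns, from left to right, in rows $m+1,m+2,\dots$. For $j\le m$ and $b\ge0$,
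$$r_v(m+b,j)=\min\big(j,\,r_{v_1}(m,j)+b\big)\ge r_w(m+b,j).$$
Hence $r_v\ge r_w$.

The first $m$ columns of $v$ are independent and the others are zero. So $\operatorname{rk}v=m=\rho_1(r_w)$, and for $h\ge2$,
$$\operatorname{rk}v^h=\operatorname{rk}v_1^{h-1}\le\rho_{h-1}(r_{w_1})\le\rho_h(r_w).$$
For the last inequality, replace a sequence $(m,j_1,\dots,j_{h-2},m)$ by $(n,m,j_1,\dots,j_{h-2},n)$ and use $r_w(n,m)=m$. ∎

## 3. Proof of Theorem A

Put $I=I_\eta$. We use the Knutson–Miller theorem ([KM, Theorem B]; for partial permutations, [MS, Theorem 16.28 and Corollary 16.29]). Over any field, and for any order selecting the antidiagonal term of every minor, it says that
$$x^M\notin\operatorname{in}I(X_v)\iff a_M\le r_v.\tag{5}$$

### Step 1. Standard monomials are not in $\operatorname{in}I$

Let $v\in\overline{\mathcal O}_\eta$ be a partial permutation and let $f\in I$ be homogeneous. We claim that $\operatorname{in}_\omega f$ vanishes on $X_v$.

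An element of $B_-vB$ has the form $u_-vsu$, with $u_-$ lower unitriangular, $s$ invertible diagonal, and $u\in U$. Put
$$D=\operatorname{diag}(t,t^2,\dots,t^n),\qquad g=u_-D^{-1}u^{-1}D,$$
$$X_t=u_-\,(D^{-1}u^{-1}D)\,vsu\,(Du_-^{-1}D^{-1}).$$
Then $X_t$ is polynomial in $t$, and $X_0=u_-vsu$. For $t\ne0$ we have $X_tD=g(vsD)g^{-1}$. This lies in $\overline{\mathcal O}_\eta$, because the powers of $vsD$ have the same ranks as those of $v$.

Now $f(XD)=t^e(\operatorname{in}_\omega f(X)+tf_1(X,t))$ for some $e$ and some polynomial $f_1$. Substitute $X=X_t$, divide by $t^e$, and set $t=0$. This proves the claim, so
$$\operatorname{in}_\omega I\subseteq J:=\bigcap_{v\in\overline{\mathcal O}_\eta}I(X_v).\tag{6}$$

If $M$ is $\eta$-standard, Lemma 1 and Proposition 3 give a partial permutation $v\in\overline{\mathcal O}_\eta$ with $a_M\le r_v$. By (5), $x^M\notin\operatorname{in}J$. By (6), $x^M\notin\operatorname{in}I$.

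### Step 2. Every other monomial has a power in $\operatorname{in}I$

Suppose that a sequence $j_0,\dots,j_h$ violates (2). For each $q$, choose an antidiagonal of length $d_q=a_M(j_{q-1},j_q)$ in the support of $M$, inside the $j_{q-1}\times j_q$ corner. Let $R_q$ and $C_q$ be its sets of rows and columns.

Consider the $h\times h$ block matrix with $X$ in each diagonal block, the identity in each block $(q+1,q)$, and zeros elsewhere. Its kernel is isomorphic to $\ker X^h$, so its rank is $(h-1)n+\operatorname{rk}X^h$.

In block $q$, select the rows $R_q\cup\{j_{q-1}+1,\dots,n\}$ and the columns $C_q\cup\{j_q+1,\dots,n\}$. The resulting minor has size
$$(h-1)n+\sum_q d_q-\sum_{q=1}^{h-1}j_q.$$
Since (2) is violated, this minor belongs to $I$.

In a nonzero term of the minor, the rows in blocks $1,\dots,q$ are matched with columns in those blocks. This leaves exactly $n-j_q$ such columns, and they must use the identity block $(q+1,q)$. So exactly $d_q$ columns of block $q$ contribute variables.

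The value of $\omega$ is least precisely when these columns are $C_q$ for every $q$. The $\omega$-initial form of the minor is therefore $\pm\prod_q\det X_{R_q,C_q}$. Its leading monomial is the product of the chosen antidiagonals, which divides $(x^M)^h$.

### Step 3. In characteristic $p>0$, the ideal $\operatorname{in}I$ is radical

Let $\Delta_i$ be the lower right $i\times i$ minor, and put
$$F=\sigma_1\cdots\sigma_n\,\Delta_1\cdots\Delta_{n-1}.$$
The leading monomial of $\sigma_i$ is $\theta_i$, so that of $F$ is $\prod_{i,j}x_{ij}$. Let $I^{[p]}$ be the ideal generated by the $p$-th powers of elements of $I$. We will show that
$$F^{p-1}I\subseteq I^{[p]}.\tag{7}$$

Every $f\in A$ is uniquely a sum $\sum_Nx^Nf_N^p$ with $0\le N_{ij}<p$. We have $f\in I^{[p]}$ exactly when all $f_N\in I$. If $g\in I$ has leading exponent $M$, apply this to $F^{p-1}g$. By (7), some element of $I$ has leading exponent $\lceil M/p\rceil$, taken entrywise. Iterating shows that $\operatorname{in}I$ is radical.

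Since $(u^pf)_N=uf_N$ and $I$ is prime, it suffices to prove (7) in the local ring at one point of $\mathcal O_\eta$. We use Arnold's transversal slice.

*The slice.* Let $\eta$ have $l$ parts, and put $m_{ab}=\min(\eta_a,\eta_b)$. Take a basis $e_{a,c}$ of $k^n$, with $1\le a\le l$ and $0\le c<\eta_a$. Define
$$Y_\xi e_{a,c}=e_{a,c+1}\quad(c<\eta_a-1),\qquad Y_\xi e_{a,\eta_a-1}=\sum_b\sum_{0\le c<m_{ab}}\xi_{abc}\,e_{b,c}.$$

Under the trace form, $[\mathrm{Mat}_n,Y_0]$ is the orthogonal complement of the centralizer of $Y_0$. For $\phi$ in that centralizer, $\operatorname{tr}(\phi\,\partial Y_\xi/\partial\xi_{abc})$ is the coefficient of $e_{a,\eta_a-1-c}$ in $\phi(e_{b,0})$. These coefficients are a system of linear coordinates on the centralizer. So the $\xi$-directions are complementary to $[\mathrm{Mat}_n,Y_0]$, and their number is the codimension of $\mathcal O_\eta$.

It follows that $\pi(g,\xi)=gY_\xi g^{-1}$ is smooth at $(1,0)$. The scheme $\pi^{-1}(\overline{\mathcal O}_\eta)$ is smooth there, has dimension $\dim G$, and contains $G\times\{0\}$. Hence $I$ generates the ideal $(\xi_{abc})$ in the local ring at $(1,0)$. By faithful flatness, (7) follows if we prove
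$$(\pi^*F)^{p-1}\cdot(\xi_{abc})\subseteq(\xi_{abc}^p).\tag{8}$$

*A weight count.* Give $\xi_{abc}$ the positive weight $\eta_a-c$, and give functions on $G$ weight zero. The sum of the weights of the variables is
$$W=\tfrac12\sum_{a,b}m_{ab}(\eta_a+\eta_b-m_{ab}+1)=\tfrac12\sum_{a,b}(\eta_a\eta_b+m_{ab})=\binom{n+1}2+\sum_a(a-1)\eta_a.$$

Put $\gamma e_{a,c}=t^ce_{a,c}$. Then $t\gamma^{-1}Y_\xi\gamma$ is obtained from $Y_\xi$ by multiplying each $\xi_{abc}$ by $t^{\eta_a-c}$. So $\pi^*\sigma_i$ is homogeneous of weight $i$.

Row and column operations over $k[\xi]$ transform $Y_\xi$ into the direct sum of the identity matrix of size $n-l$ and the $l\times l$ matrix $(\xi_{ab0})$. For $q<l$, the function $\pi^*\Delta_{n-q}$ therefore lies in the ideal of $(l-q)$-minors of $(\xi_{ab0})$. Thus, for every $q$, all its terms have weight at least $\sum_{a>q}\eta_a$.

Adding these bounds shows that all terms of $\pi^*F$ have weight at least $W$. Every term on the left of (8) then has weight greater than $(p-1)W$. It must contain some variable to a power at least $p$. This proves (8).

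### Step 4. The nilpotent case

Steps 1–3 prove part 1 for $\mathcal O_\eta$ in positive characteristic.

The dimension of $k[\overline{\mathcal O}_\eta]_d$ is the rank of the linear map $f\mapsto f(gY_0\operatorname{adj}g)$ on $A_d$, where $g$ is a generic matrix. This map is defined over $\mathbb Z$, so its rank in characteristic zero equals its rank modulo a large prime. Together with Step 1, this proves part 1 for $\mathcal O_\eta$ in characteristic zero.

Step 1 now gives $\operatorname{in}J\subseteq\operatorname{in}I$, so equality holds in (6). The variety of $\operatorname{in}_\omega I$ is the special fibre of a flat family over $\mathbb A^1$ with irreducible total space. By the principal ideal theorem, all its components have dimension $\dim\mathcal O_\eta$.

Finally, applying (6) to the class of $v$ itself gives $\dim X_v\le\dim(G\cdot v)$. So every component $X_v$ has $v\in\mathcal O_\eta$. This proves part 2.

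### Step 5. Arbitrary classes

This is the associated cone argument of Borho and Kraft. For each eigenvalue of $C$, take the column lengths of its Jordan type. Together these are the parts of $\eta'$. Let $P$ be the standard parabolic subgroup with these block sizes, in decreasing order, and let $\mathfrak n$ be its nilradical. Let $z$ act on each block by the corresponding eigenvalue. Then
$$\overline C=G\cdot(z+\mathfrak n),\qquad\overline{\mathcal O}_\eta=G\cdot\mathfrak n.$$
The top-degree form of any element of $I(\overline C)$ vanishes on $G\cdot\mathfrak n$. We obtain a graded surjection $\operatorname{gr}k[\overline C]\to k[\overline{\mathcal O}_\eta]$.

The map $G\times^P\mathfrak n\to\overline{\mathcal O}_\eta$ is proper and birational, and its target is normal [KP, Do]. So $k[\overline{\mathcal O}_\eta]_e=\operatorname{ind}_P^Gk[\mathfrak n]_e$ for every $e$.

The space $k[\overline C]_{\le d}$ embeds in $\operatorname{ind}_P^Gk[z+\mathfrak n]_{\le d}$. The $P$-module $k[z+\mathfrak n]_{\le d}$ is filtered with sections $k[\mathfrak n]_e$ for $e\le d$. Left exactness of induction gives
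$$\dim k[\overline C]_{\le d}\le\sum_{e\le d}\dim k[\overline{\mathcal O}_\eta]_e.$$
Hence
$$\operatorname{gr}k[\overline C]=k[\overline{\mathcal O}_\eta].\tag{9}$$
Our monomial order refines degree, so $\operatorname{in}I(\overline C)=\operatorname{in}I_\eta$. ∎

## 4. The polynomials $f_M$

Fix a dominant $M$. Put $\chi'_c=\#\{i:\chi_i\ge c\}$ and
$$\Lambda_\chi={\det}^{\chi_n}\otimes\bigotimes_{\chi_n<c\le\kappa_1}\wedge^{\chi'_c}k^n.$$
This module has highest weight $\chi$, with multiplicity one. A tableau $\tau$ gives a vector $e_\tau\in\Lambda_\chi$ by wedging the standard basis vectors listed in each column.

**Lemma 4.** There is a $G$-homomorphism $\psi_M:\Lambda_\chi\to A$ with $\psi_M(e_\tau)=\pm f_{M,\tau}$. Its image is homogeneous of degree $\sum M_{ij}$. In particular, $f_M\in A^U_\chi$.

*Proof.* For each $c$, append to $\mathcal D$ a list of $\chi'_c$ column vectors supported in row block $c$. Call all these vectors $\mathbf v$, and let $\Psi(X;\mathbf v)$ be the determinant of the resulting square matrix. It is multilinear, and alternating in each list.

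There are $\kappa_1-\chi_n$ row blocks and $\kappa_1$ column blocks in $\mathcal D$. Therefore
$$\Psi(g^{-1}Xg;\mathbf v)=(\det g)^{\chi_n}\Psi(X;g\mathbf v).$$
Taking the coefficient of $z^{[M]}$ defines $\psi_M$. Each $x$-variable comes with one $z$-variable, which gives the degree. The highest weight vector of $\Lambda_\chi$ maps to $\pm f_M$. ∎

**Proposition 5.** The leading term of $f_M$ is $\pm x^M$.

*Proof.* Put $\kappa_i^j=\chi_i+M_{i,>j}$, so that $\kappa^0=\kappa$ and $\kappa^n=\chi$. Condition (D2) says that $\kappa_i^j\ge\kappa_{i+1}^{j-1}$. In particular, each $\kappa^j$ is weakly decreasing.

Consider the diagrams
$$K=\{(j,d):1\le d\le\kappa_j\},\qquad L=\{(i,c):\chi_i<c\le\kappa_i\}.$$
Define a bijection $\alpha:K\to L$ by
$$\alpha(j,\,M_{>i,j}+t)=(i,\,\kappa_i^j+t)\qquad(1\le t\le M_{ij}).$$
For a bijection $\beta:K\to L$, put $x^\beta=\prod x_{ij}$ and $z^\beta=\prod z_{cd}$, both products being over the pairs $\beta(j,d)=(i,c)$. Then $x^\alpha=x^M$ and $z^\alpha=z^{[M]}$.

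*(a) If $\alpha(j,d)=(i,c)$ and $\alpha(j+1,d)=(i',c')$, then $c'\ge c$.*

By (D1),
$$M_{>i,j}<d\le M_{\ge i',j+1}\le M_{>i',j},$$
so $i'<i$. If $i'=i-1$, then (D1) and (D2) give
$$c'=\kappa_{i-1}^{j+1}+d-M_{\ge i,j+1}\ge\kappa_i^j+d-M_{>i,j}=c.$$
If $i'\le i-2$, then $c'>\kappa_{i'}^{j+1}\ge\kappa_{i'+2}^{j-1}\ge\kappa_i^{j-1}\ge c$.

*(b) The terms of least $\omega$.*

Expand the determinant defining $f_M$. In a term with $z$-part $z^{[M]}$, exactly $\#\{j:\kappa_j\ge d\}$ columns of block $d$ contribute variables. So $\omega$ is least precisely when the contributing columns are those indexed by $K$.

Every other column $(j,d)$ then uses the $1$ in row $(j,d)$. The remaining rows are indexed by $L$. Hence these terms contribute
$$\sum_{\beta:\ z^\beta=z^\alpha}\pm x^\beta.$$
(This sum is a twisted bideterminant in the sense of [DT].) It remains to show that $x^\beta<x^\alpha$ for every $\beta\ne\alpha$ in it.

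*(c) Comparison with $\alpha$.*

Let $j$ be the first row of $K$ on which $\beta$ and $\alpha$ differ. For a cell in that row, write $\alpha(j,d)=(i,c)$ and $\beta(j,d)=(i',c')$.

Since $z^\beta=z^\alpha$ and the maps agree on earlier rows, $c'$ is the second coordinate of $\alpha(j',d)$ for some $j'\ge j$. By (a), $c'\ge c$. The earlier rows have used all cells of row $i'$ of $L$ beyond column $\kappa_{i'}^{j-1}$. Therefore
$$\kappa_i^j<c\le c'\le\kappa_{i'}^{j-1}.\tag{10}$$
By (D2), this forces $i'\le i$.

Suppose $i'=i$ for every $d$. By (10), $\beta$ then maps row $j$ onto the same set as $\alpha$ does, and never decreases a second coordinate. So the maps agree on row $j$, a contradiction.

Thus $i'<i$ for some $d$. The monomials $x^\beta$ and $x^\alpha$ agree in the variables of the first $j-1$ columns, and $x^\beta$ is lexicographically smaller in those of column $j$. ∎

## 5. Proofs of Theorems B and C

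We first show that the standard monomials form a crystal for the conjugation action.

Fix $1\le i<n$. In a word, match letters $i+1$ with later letters $i$, as brackets. The unmatched letters form a subword $i^\varphi(i+1)^\varepsilon$. The operator $\tilde f_i$ changes the last unmatched $i$ to $i+1$, and $\tilde e_i$ changes the first unmatched $i+1$ to $i$. These operators commute with insertion and fix the recording tableau. On a tableau they act through its column reading word.

The *column word* of $M$ is the row word of its transpose. Write $\varphi,\varepsilon$ for the numbers attached to the row word, and $\varphi',\varepsilon'$ for those attached to the column word.

The RSK correspondence identifies $M$ with the pair of insertion tableaux of these two words. The operators on one word fix the tableau of the other. Thus $\mathbb N^{n\times n}$, with weight function $\chi$, is identified with the crystal
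$$\bigsqcup_\lambda B(\lambda)\otimes B(\lambda)^\vee,$$
the column word giving the first factor. By Kashiwara's tensor product rule, the raising operator $\tilde E_i$ applies

- $\tilde f_i$ to the row word, if $\varphi>\varphi'$;
- $\tilde e_i$ to the column word, if $\varphi\le\varphi'$.

Each connected component has a unique element killed by all $\tilde E_i$. The character of the component is the Weyl character of that element's weight.

A matrix is killed by $\tilde E_i$ exactly when $\varepsilon'=0$ and $\varphi\le\varphi'$. If $\varepsilon'=0$, then $\varphi'=\kappa_i-\kappa_{i+1}$. Counting unmatched letters gives
$$\varepsilon'=\max_b\,(M_{\ge b,i+1}-M_{>b,i}),\qquad\varphi=\max_j\,(M_{i,\le j}-M_{i+1,<j}).$$
Hence the highest weight elements of the crystal are exactly the dominant matrices.

**Proposition 6.** Each function $M\mapsto\rho_h(a_M)$ is constant on the connected components of this crystal.

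*Proof.* We need two facts about the row word. Their transposes hold for the column word. Note that an $i$ in a prefix is unmatched in that prefix exactly when it is unmatched in the whole word.

*(i) If $\varphi=0$, then $a_M$ is reducible at $i$.* Every $P_j$ then has no unmatched $i$. So its first column cannot contain $i$ without also containing $i+1$. By (3), this is condition (4).

*(ii) Applying $\tilde f_i$ changes $a_M$ at most in row $i$, and not at all if $\varphi\ge2$.* If the changed letter is outside the prefix defining $P_j$, then $P_j$ is unchanged. Otherwise $P_j$ has $\varphi$ unmatched letters $i$, and it is replaced by $\tilde f_iP_j$. By (3), only $a_M(i,j)$ can change. An unmatched $i$ in the first column is the first unmatched $i$ of the reading word, so it is not changed when $\varphi\ge2$.

Now let $M'=\tilde E_iM$. By the rule for $\tilde E_i$, the number $\min(\varphi,\varphi')$ is the same for $M$ and $M'$. One of the two matrices is obtained from the other by applying $\tilde f_i$ to one of its words.

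If the minimum is positive, that word has at least two unmatched letters $i$. Then $a_M=a_{M'}$ by (ii). If the minimum is zero, (i) and (ii) show that Lemma 2 applies. ∎

**Proof of Theorem B.** The opening assertion is Lemma 4 together with Proposition 5.

Let $R=k[\overline{\mathcal O}_\eta]_d$. By Theorem A, its character is the sum of the weights of the $\eta$-standard monomials of degree $d$. By Proposition 6, this is the sum of the Weyl characters of the $\chi(M)$, over the dominant $\eta$-standard $M$ of degree $d$.

The module $R$ has a good filtration [Do, Theorem 2.2a]. Therefore $\dim R^U_\chi$ is the coefficient of the Weyl character of $\chi$ in its character [J, II.4.16]. This is the number of such $M$ of weight $\chi$.

The corresponding $f_M$ are independent in $R$, because their leading monomials are distinct and lie outside $\operatorname{in}I_\eta$. So they form a basis of $R^U_\chi$. This proves part 3 for nilpotent classes. The general case follows from (9), by subtracting top-degree parts successively.

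The module $A_d$ also has a good filtration. The same count with all monomials proves part 1.

For part 2, the leading monomials $\theta_i$ of the $\sigma_i$ are squarefree and pairwise coprime. So the $\sigma_i$ form a Gröbner basis of a radical ideal, which must be $I_{(n)}$. Hence the $(n)$-standard monomials are those divisible by no $\theta_i$.

Every monomial is uniquely the product of an $(n)$-standard monomial and a monomial in the $\theta_i$. It follows that the products $\sigma_1^{b_1}\cdots\sigma_n^{b_n}f_M$, with $M$ dominant and $(n)$-standard, have distinct leading monomials. Since each $\theta_i$ has weight zero, it also follows that
$$\operatorname{ch}_qA=\frac{\operatorname{ch}_qk[\overline{\mathcal O}_{(n)}]}{\prod_{i=1}^n(1-q^i)}.$$
So the number of these products of degree $d$ and weight $\chi$ is $\dim(A_d)^U_\chi$. They form a basis, which proves part 2. ∎

**Proof of Theorem C.** By (9), it suffices to treat $R=k[\overline{\mathcal O}_\eta]_d$ and $R=A_d$.

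We have $\operatorname{Ext}^1_G(\nabla(\lambda),\nabla(\nu))=0$ unless $\lambda>\nu$ in dominance order [J]. So a good filtration of $R$ can be arranged with lexicographically increasing weights. This gives submodules $R_{<\chi}\subseteq R_{\le\chi}$ with
$$R_{\le\chi}/R_{<\chi}\cong\nabla(\chi)^{\oplus m},\qquad m=\dim R^U_\chi.$$

If $\nu$ is lexicographically greater than $\chi$, then $\nu$ is not a weight of $\Lambda_\chi$, so $\operatorname{Hom}_G(\Lambda_\chi,\nabla(\nu))=0$. Hence $\psi_M$ takes values in $R_{\le\chi}$ when $\chi(M)=\chi$.

By Frobenius reciprocity, $\operatorname{Hom}_G(\Lambda_\chi,\nabla(\chi))$ has dimension at most one. It is spanned by the Schur map, which is surjective and sends the semistandard $e_\tau$ to a basis [ABW]. So the maps $\psi_M$, for the $m$ matrices of weight $\chi$ given by Theorem B, induce a homomorphism
$$\bigoplus_M\nabla(\chi)\longrightarrow R_{\le\chi}/R_{<\chi}.$$
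It is bijective on the $\chi$-weight space, because the $f_M$ are independent and $\chi$ is not a weight of $R_{<\chi}$. Since $\operatorname{End}_G\nabla(\chi)=k$, it is an isomorphism. Induction along the filtration gives all the assertions. ∎

## 6. Proof of Theorem D

### Definitions and known facts

The *cocharge word* $\operatorname{cc}(w)$ of a permutation $w$ is obtained by labelling its letters. Label $1$ by $0$. Give $i+1$ the label of $i$ if it lies to the right of $i$, and that label plus one otherwise.

Standardization recovers $w$ from $\operatorname{cc}(w)$, so the two words have the same insertion shape. A word in $\mathbb N^n$ is a cocharge word exactly when every positive value $j$ in it has an occurrence to the left of some $j-1$.

For a standard tableau $S$, the labelling $\operatorname{cc}(S)$ comes from its reading word, which lists the rows from last to first, each from left to right. The rows of $\operatorname{cc}(S)$ are weakly increasing.

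We use the following facts; see [CGH, §2] for references.

- **(G1)** The irreducible $\mathfrak S_n$-module $V_\lambda$ has multiplicity $K_{\lambda\mu}$ in $R_\mu$. By Lascoux's theorem, this is the number of standard $S$ of shape $\lambda$ with $\operatorname{ctype}(S)\unrhd\mu$.
- **(G2)** If $\nu\unrhd\mu$, then $J_\mu\subseteq J_\nu$. Let $\mathcal Y$ be a set partition with block sizes $\nu'_1,\nu'_2,\dots$, and let $J_{\mathcal Y}$ be generated by the positive-degree elementary symmetric polynomials of each block. Then $J_\nu\subseteq J_{\mathcal Y}$. Indeed, by a theorem of Bergeron and Garsia, $J_\nu$ acting by differentiation kills the product of the Vandermonde determinants of the blocks, whose annihilator is $J_{\mathcal Y}$.
- **(G3)** By [Bl], the catabolizability type of the insertion tableau $P(w)$ is computed as follows. Start with an empty diagram with rows numbered $0,1,\dots$, and scan $\operatorname{cc}(w)$ repeatedly from right to left. On reading a letter $c$, add a box to row $c$ and delete the letter, if this gives a Young diagram. Otherwise increase the letter by one. The final diagram is $\operatorname{ctype}(P(w))$.

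Order words in $\mathbb N^n$ by comparing their decreasing rearrangements lexicographically. Break ties by preferring the larger letter at the last position where the words differ. Two words that agree outside a set of positions compare as their restrictions to that set do.

Identifying $a$ with $y^a$, we speak of the leading word of a homogeneous polynomial. For a graded subspace $E$, let $\mathcal L(E)$ be the set of its leading words. In each degree, $|\mathcal L(E)|=\dim E$.

The next lemma is due to Carlsson and Chou [CC] and Hanada [Ha]. We include the argument in our conventions.

**Lemma 7.** The words outside $\mathcal L(J_\mu)$ are the $\operatorname{cc}(w)$ with $\operatorname{ctype}(P(w))\unrhd\mu$.

*Proof.* Suppose the restriction of a word $a$ to a block $Y$ of $\mathcal Y$ is not a cocharge word. Choose a value $j>0$ occurring in $Y$ with no occurrence to the left of a $j-1$ in $Y$. Subtract one from the letters at least $j$ in $Y$, say $r$ of them, to obtain $b$. Then $e_r(y_i:i\in Y)\,y^b$ lies in $J_{\mathcal Y}$ and has leading word $a$.

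The remaining words number $\prod_Y|Y|!$, which is the codimension of $J_{\mathcal Y}$. So none of them lies in $\mathcal L(J_{\mathcal Y})$.

Now run (G3) on $\operatorname{cc}(w)$, with output $\nu\unrhd\mu$. Partition the positions according to the columns in which their boxes are placed. A letter of original value $c$ placed during scan $q\ge0$ lands in row $c+q$. Along a column, the original values therefore start at $0$ and rise by at most one at each step. A rise occurs only within a single scan, so the larger letter lies to the left.

Thus each block carries a cocharge word. By (G2), $\operatorname{cc}(w)\notin\mathcal L(J_\mu)$. By (G1) and the Robinson–Schensted correspondence, the number of these words is $\dim R_\mu$. So there are no others. ∎

### Isotypic components

For a set $\Pi$ of partitions of $n$, let $E_\Pi$ be the sum of the corresponding isotypic components of $\mathbb C[y]$. The counting device in the next proof is the one used for determinantal ideals by Bruns and Conca [BC].

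**Lemma 8.** If $\Pi$ is upward closed in dominance order, then $\mathcal L(E_\Pi)$ is the set of words whose insertion shape lies in $\Pi$.

*Proof.* By Young's rule and RSK, the two sets have the same size in each degree, for any $\Pi$. So either inclusion implies equality.

First let $\Pi=\{\lambda:\lambda_1+\dots+\lambda_r\ge m\}$, and let $a$ have shape in $\Pi$. By Greene's theorem, $a$ has $r$ disjoint weakly increasing subsequences of total length at least $m$. Symmetrize $y^a$ over the positions of each subsequence. The result has leading word $a$, and it lies in $E_\Pi$ by Young's rule. So the lemma holds for this $\Pi$.

If it holds for $\Pi$ and $\Pi'$, then it holds for their intersection and union, because
$$\mathcal L(E_{\Pi\cap\Pi'})\subseteq\mathcal L(E_\Pi)\cap\mathcal L(E_{\Pi'}),\qquad\mathcal L(E_{\Pi\cup\Pi'})\supseteq\mathcal L(E_\Pi)\cup\mathcal L(E_{\Pi'}).$$
Every upward closed set is a union of intersections of sets of the first kind. ∎

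**Proof of Theorem D.** Fix $\lambda$, and put $\Pi=\{\nu:\nu\rhd\lambda\}$. By Lemmas 7 and 8, the number of words outside $\mathcal L(J_\mu)\cup\mathcal L(E_\Pi)$ is $\sum_{\nu\notin\Pi}K_{\nu\mu}\dim V_\nu$. By (G1), this is the codimension of $J_\mu+E_\Pi$. Hence
$$\mathcal L(J_\mu+E_\Pi)=\mathcal L(J_\mu)\cup\mathcal L(E_\Pi).\tag{11}$$

Let $T_0$ number the boxes of $\lambda$ in reading order. For standard $S$ of shape $\lambda$ with $\operatorname{ctype}(S)\unrhd\mu$, let $w_S$ be its reading word, and put
$$g_S=\mathsf a_{T_0}\,y^{\operatorname{cc}(w_S)}.$$
The rows of $\operatorname{cc}(S)$ weakly increase, so the leading word of $g_S$ is $\operatorname{cc}(w_S)$. These words are distinct, have shape $\lambda$, and lie outside $\mathcal L(J_\mu)$. By (11), the $g_S$ are independent modulo $J_\mu+E_\Pi$.

By Young's rule, $g_S$ has components only of types $\nu\unrhd\lambda$. So the $\lambda$-components of the $g_S$ are independent in $R_\mu$. The operator $\mathsf b_{T_0}$ is injective on the line $\mathsf a_{T_0}V_\lambda$. Therefore the polynomials $F_{T_0}^S=\mathsf b_{T_0}g_S$ are independent in $R_\mu$.

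There are $K_{\lambda\mu}$ of them, so they form a basis of
$$\mathsf b_{T_0}\mathsf a_{T_0}R_\mu\cong\operatorname{Hom}_{\mathfrak S_n}(V_\lambda,R_\mu).$$
The $\lambda$-isotypic component of $R_\mu$ is thus the direct sum of the irreducible modules generated by the $F_{T_0}^S$.

Finally, $F^S_{\sigma T_0}=\sigma F^S_{T_0}$ for $\sigma\in\mathfrak S_n$. By the standard basis theorem for Specht modules, the $F_T^S$ with $T$ standard form a basis of the summand indexed by $S$. ∎
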